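\documentclass{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\uloc}{\mathrm{ul}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title[Soliton Resolution for DNLS in $L^2$]{Soliton Resolution for the Derivative Nonlinear Schr\"odinger Equation with Arbitrary $L^2$ Data}
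\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for the derivative nonlinear Schr\"odinger equation on the line for every initial datum in the scaling-critical space $L^2$. The datum may have spectral singularities, multiple eigenvalues, infinitely many eigenvalues, or eigenvalues embedded in the continuous spectrum. For large times the solution separates into decoupled solitons and breathers, bright or algebraic, and a remainder. The remainder tends to zero in the uniformly local $L^2$ norm, and in $L^\infty$ when the datum is in $H^1$. A conserved spectral measure determines the eigenvalues of the solitons and the limiting distribution of the remainder's mass among velocities. Resolution was previously known for generic data in the weighted space $H^{2,2}$, by work of Jenkins, Liu, Perry and Sulem. Our proof replaces steepest descent by a positivity argument for the trace formula. It also gives asymptotic stability of the algebraic soliton in $L^2$.
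\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper establishes soliton resolution for the derivative nonlinear Schr\"odinger equation (DNLS)
\begin{equation}\label{DNLS}
iu_t+u_{xx}+i(|u|^2u)_x=0,\qquad u(x,0)=u_0(x),
\end{equation}
for all $u_0\in L^2(\R)$. The opposite sign of the nonlinearity reduces to this one under $x\mapsto-x$. We write $u(t)=u(\cdot,t)$ and call $\|u(t)\|_2^2$ the mass.

Our starting point is the theorem of Jenkins, Liu, Perry and Sulem \cite{JLPS18}, which builds on \cite{KV99,LPS18,BJM18}. They take $u_0$ in $H^{2,2}(\R)=\{f\in H^2:x^2f\in L^2\}$ and assume that the inverse transmission coefficient has no real zeros (spectral singularities) and finitely many nonreal zeros, all simple. They show that in each space-time cone the solution is a multi-soliton plus an explicit term of order $|t|^{-1/2}$, up to $O(|t|^{-3/4})$. The same authors later constructed global solutions with arbitrary spectral singularities, leaving their large-time behavior open \cite{JLPS20}. Global well-posedness has since been proved in $H^{1/2}$ by Bahouri and Perelman \cite{BP22} and in $L^2$ by Harrop-Griffiths, Killip, Ntekoume and Vi\c{s}an \cite{HKNV}. Byars \cite{By25} obtained modified scattering for small localized data without inverse scattering, and Shen, Wu and Yang \cite{SWY26} proved orbital stability of the algebraic soliton in $H^1$. To our knowledge, resolution has remained open even for general Schwartz data.

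For the focusing cubic NLS equation, particular nongeneric spectra are treated in \cite{Ka96,WCF21}. For the defocusing equation, which has no solitons in $L^2$, Chen \cite{Ch26} recently identified the asymptotic amplitude of every $L^2$ solution in terms of the transmission coefficient. Theorem~\ref{thm:main}(iv) below is a weak-convergence counterpart of his result. There are also recent resolution and stability theorems for the Benjamin--Ono equation \cite{GGM26,GG26,PT26,BKV26} and for the Calogero--Moser derivative NLS equation \cite{KK24,TZ26}, both of which have self-adjoint Lax operators.

\subsection{The Spectral Data}

We use two facts about the flow.
\begin{itemize}
\item[(W)] Schwartz data give global Schwartz solutions, and the solution map extends to a jointly continuous map $\R\times L^2\to L^2$ \cite[Theorem 1.1]{HKNV}. By a solution we mean an orbit of this extension.
\item[(E)] The union of the orbits of an $L^2$-bounded, $L^2$-equicontinuous set of Schwartz data is bounded and equicontinuous. Orbits of $H^1$-bounded sets of Schwartz data are $H^1$-bounded \cite[Theorem 1.2, Corollary 1.3]{HKV23}.
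\end{itemize}
By approximation, every orbit $\{u(t):t\in\R\}$ is bounded and equicontinuous in $L^2$, and bounded in $H^1$ if $u_0\in H^1$. In particular, \emph{the translates of the functions $u(t)$ form a precompact subset of $L^2_\loc$}.

Put
\[
\HH=\{\lam\neq0:\Im\lam\ge0\},\qquad \HH'=\C^+\cup(-\infty,0).
\]
For $\lam=s+iy\in\HH$ we take $\arg\lam\in[0,\pi]$ and $\zeta=\sqrt\lam$ in the closed first quadrant. The Lax pair of Kaup and Newell \cite{KN78} is
\begin{align}
\psi_x&=(-i\lam\sigma_3+\zeta P)\psi,\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
P=\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix},\label{Lx}\\
\psi_t&=\bigl(-2i\lam^2\sigma_3+2\zeta^3P+i\lam|u|^2\sigma_3+i\zeta\sigma_3P_x-\zeta|u|^2P\bigr)\psi.\label{Lt}
\end{align}
For a potential $v\in L^2$ and $\lam\in\C^+$, equation \eqref{Lx} has Jost solutions $m^-e^{-i\lam x}$ and $m^+e^{i\lam x}$, where $m^-\to(1,0)^T$ as $x\to-\infty$ and $m^+\to(0,1)^T$ as $x\to+\infty$. We write
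\[
M(x,\lam)=(m^-,m^+)=\begin{pmatrix}a_-&b_+\\ b_-&a_+\end{pmatrix},\qquad a(\lam)=\det M(x,\lam),
\]
and indicate the potential in square brackets when needed. At a zero $\lam_j$ of $a$, the \emph{norming constant} $c_j\ne0$ is defined by $m^-(0,\lam_j)=c_jm^+(0,\lam_j)$.

A \emph{spectral pair} $(Z,\nu)$ consists of a counting measure $Z=\sum_j\delta_{\lam_j}$ on $\HH'$, with repetitions allowed, and a positive measure $\nu$ on $\R\setminus\{0\}$, such that
\begin{equation}\label{mu}
\mu=\sum_j4\arg\lam_j\,\delta_{\lam_j}+\nu
\end{equation}
is finite. To such a pair we attach the function
\[
\calA[Z,\nu](\lam)=\prod_jB_{\lam_j}(\lam)\,\exp\Bigl(\frac i2\int_\R\frac{\lam\,d\nu(w)}{w-\lam}\Bigr),\qquad
B_z(\lam)=\frac{1-\lam/z}{1-\lam/\bar z}.
\]
For Schwartz $v$ there is exactly one spectral pair with $Z$ carried by $\C^+$ and
\begin{equation}\label{trace}
a[v]=\calA[Z,\nu],\qquad \mu(\HH)=\|v\|_2^2 .
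\end{equation}
This is the trace formula of \cite{BP22,HKV23}. The absolutely continuous part of $\nu$ has density $-2\log|a(s)|/(\pi s)$.

For $v\in L^2$ the function $a$ no longer accounts for all the mass. The solitary waves of \eqref{DNLS} are $e^{4i|z|^2t}Q_z(x+4t\Re z)$, $z\in\HH'$, where
\begin{equation}\label{Q}
\begin{gathered}
Q_z(x)=|Q_z(x)|\exp\Bigl(-2ix\Re z-\frac{3i}4\int_{-\infty}^x|Q_z|^2\Bigr),\\
|Q_z(x)|^2=\frac{8(\Im z)^2}{|z|\cosh(4x\Im z)+\Re z}\ \ (z\in\C^+),\qquad
|Q_z(x)|^2=\frac{16|z|}{1+16z^2x^2}\ \ (z<0).
\end{gathered}
\end{equation}
They have mass $4\arg z$. The algebraic solitons, those with $z<0$, have mass $4\pi$ although $a\equiv1$. It is suggested in \cite{HKV23}, following \cite{KPR06}, that such a $z$ be viewed as a zero of $a$ which has reached the boundary, and \cite{SWY26} tracks this zero for Schwartz data near $Q_z$ in $H^1$. Our first theorem makes this picture precise on all of $L^2$. \emph{Vague} convergence of measures refers to continuous test functions of compact support, and \emph{narrow} convergence to bounded continuous ones.

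\begin{theorem}\label{thm:data}
The maps $v\mapsto\mu[v]$ and $v\mapsto Z[v]$ extend continuously from Schwartz space to $L^2(\R)$, for narrow convergence on $\HH$ and vague convergence on $\HH'$ respectively. For every $v\in L^2$ the extensions come from a spectral pair $(Z[v],\nu[v])$ satisfying \eqref{trace}. This pair is conserved by \eqref{DNLS}. The measure $\nu[v]$ has no atoms on $(-\infty,0)$. If $v\in L^1\cap L^2$, then $Z[v]$ is carried by $\C^+$.
\end{theorem}

We call the points $\lam_j$ the \emph{eigenvalues} of $v$, and the real ones \emph{embedded}. The nonreal eigenvalues are the zeros of $a$, with their multiplicities.

\subsection{Soliton Resolution}

Solitons with equal velocities need not separate, so the elementary objects are the following.

\begin{definition}
A \emph{breather} is a nonzero $S\in L^2$ such that $\nu[S]=0$, all eigenvalues of $S$ have the same real part $\xi(S)$, and the nonreal eigenvalues are simple.
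\end{definition}

Recall that for distinct $\lam_1,\dots,\lam_N\in\C^+$ and nonzero $c_1,\dots,c_N$ there is a Schwartz potential with $a=\prod B_{\lam_j}$ and norming constants $c_j$. This \emph{classical $N$-soliton} is computed from a finite linear system and depends continuously on the $c_j$; see \cite{KN78} and \cite[Appendix B]{JLPS18}.

\begin{proposition}\label{prop:breather}
Let $S$ be a breather with $N\le\infty$ eigenvalues.
\begin{itemize}
\item[(i)] If $N=1$, then $S=e^{i\gamma}Q_{\lam_1}(\cdot-x_0)$ for some $\gamma,x_0\in\R$.
\item[(ii)] If $N<\infty$, then $m^+=(\zeta p,q)^T/\prod_j(1-\lam/\bar\lam_j)$ with polynomials $p=\sum_{k<N}p_k(x)\lam^k$ and $q=\sum_{k\le N}q_k(x)\lam^k$. Their coefficients solve an autonomous system of ordinary differential equations, and $S=2ip_{N-1}/q_N$.
\item[(iii)] Suppose that no eigenvalue is embedded. If $N<\infty$, then $S$ is the classical $N$-soliton with the same eigenvalues and norming constants. If $N=\infty$, it is the $L^2$ limit of the classical solitons built on the first $n$ of them.
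\end{itemize}
\end{proposition}

These cases are exhaustive: by \eqref{mu}, $N=\infty$ forces $\xi(S)>0$, while an embedded eigenvalue forces $\xi(S)<0$. Set $\|f\|_\uloc=\sup_x\|f\|_{L^2(x,x+1)}$. Our main result is:

\begin{theorem}\label{thm:main}
Let $u$ solve \eqref{DNLS} with $u_0\in L^2(\R)$, and let $(Z,\nu)$ be the spectral pair of $u_0$. For each $t$ there is a finite, possibly empty, family of breathers $S_k(t)$ such that the decomposition
\[
u(t)=\sum_kS_k(t)+r(t)
\]
has the following properties as $|t|\to\infty$.
\begin{itemize}
\item[(i)] The remainder disperses: $\|r(t)\|_\uloc\to0$. If $u_0\in H^1$, then $\|r(t)\|_\infty\to0$.
\item[(ii)] The breathers share out the eigenvalues of $u_0$: $\sum_kZ[S_k(t)]\le Z$ and
\[
\sum_k\|S_k(t)\|_2^2\to4\sum_j\arg\lam_j .
\]
In particular, each eigenvalue is eventually used with its full multiplicity.
\item[(iii)] The terms decouple, and $S_k$ travels with velocity $-4\xi(S_k)$:
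\[
\sum_{k\ne l}\|S_kS_l\|_1+\sum_k\|S_kr\|_1+\sum_k\int\min\Bigl\{1,\Bigl|\frac xt+4\xi(S_k)\Bigr|\Bigr\}|S_k|^2\,dx\to0 .
\]
\item[(iv)] For every bounded continuous function $\varphi$,
\[
\int\varphi\Bigl(-\frac x{4t}\Bigr)|r(x,t)|^2\,dx\to\int\varphi\,d\nu .
\]
\end{itemize}
\end{theorem}

If distinct eigenvalues have distinct real parts and the embedded ones are simple, every $S_k$ is a single soliton. The theorem then reads
\[
\Bigl\|u(t)-\sum_{j\le N(t)}e^{i\gamma_j(t)}Q_{\lam_j}(\cdot-x_j(t))\Bigr\|_\uloc\to0,\qquad \frac{x_j(t)}t\to-4\Re\lam_j,
\]
where $N(t)$ tends to the number of eigenvalues. Thus a nonreal eigenvalue of multiplicity $k$ produces $k$ separating solitons, and an embedded eigenvalue produces an algebraic soliton. Spectral singularities and the singular part of $\nu$ never produce a coherent structure.

At simple nonreal eigenvalues the positions and phases have explicit limits, with no decay assumption on $u_0$.

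\begin{theorem}\label{thm:shifts}
Let $u_0\in L^2$ and $\xi\in\R$. Suppose that $\mu[u_0]$ has no atom at $\xi$ and that the line $\Re\lam=\xi$ carries finitely many eigenvalues $\lam_j$, all simple. Let $A_<$ and $A_>$ be the functions $\calA$ of the restrictions of $(Z,\nu)$ to $\{\Re\lam<\xi\}$ and $\{\Re\lam>\xi\}$. Let $S_\xi^\pm(t)$ be the solution whose initial datum is the classical soliton with these eigenvalues and with norming constants
\[
c_j^\pm=c_j\bigl(A_<(\lam_j)/A_>(\lam_j)\bigr)^{\pm1}.
\]
Then, for every function $\ell(t)=o(|t|)$,
\[
\bigl\|\bigl(u(t)-S^\pm_\xi(t)\bigr)\one_{|x+4\xi t|\le\ell(t)}\bigr\|_\uloc\to0,\qquad t\to\pm\infty .
\]
If $u_0$ has finitely many eigenvalues and the hypothesis holds at each of their real parts $\xi$, then $\|u(t)-\sum_\xi S_\xi^\pm(t)\|_\uloc\to0$ as $t\to\pm\infty$.
\end{theorem}

Combining resolution with the continuity of the spectral data gives asymptotic stability of every right-moving soliton, including the algebraic ones.

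\begin{corollary}\label{cor:stab}
Let $z\in\HH'$ with $\Re z<0$, and let $\eps>0$. If $\|u_0-Q_z\|_2$ is small enough, there are $z'\in\HH'$ with $|z'-z|<\eps$, phases $\gamma(t)$, and positions $x(t)=-4t\Re z'+o(|t|)$ such that $e^{-i\gamma(t)}u(\cdot+x(t),t)\to Q_{z'}$ in $L^2_\loc$ as $|t|\to\infty$.
\end{corollary}

\begin{remark}
The data of \cite{JLPS18} satisfy all the hypotheses of Theorem~\ref{thm:shifts}, which for them gives the leading term found there. We obtain neither a rate of convergence nor the phase of the radiation, so on that class the expansion of \cite{JLPS18} remains more precise. For general $L^2$ data even the free Schr\"odinger flow has no rate of decay, and for the defocusing cubic equation the usual logarithmic phase law fails \cite{Ch26}.
\end{remark}

Here is the plan of the paper. In Section~\ref{sec:data} we show that $\mu$ and $Z$ are asymptotically additive when a potential is cut at a place where it is small, and deduce Theorem~\ref{thm:data}. Asymptotic factorization of the transmission coefficient was used in \cite{BP22,KV22}, and half-line factorization is a basic tool of nonlinear Fourier analysis \cite{TT12}. The additional point here is to follow zeros onto the negative axis, where the limit of $a$ loses sight of them.

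Section~\ref{sec:prop} contains the main step. The transfer matrix of the Lax pair along the ray $x=-4\xi t$ has a positive spectral measure of its own. Additivity then forces the part of $\mu$ in $\{\Re\lam>\xi\}$ to end up on the left of the ray. Consequently, the spectral measure of any limit of translates of $u(t)$ lives on one vertical line. That such limits should be reflectionless is suggested by Remling's theorem for Jacobi matrices \cite{Re11}. A limit could still have a multiple eigenvalue, or an atom of $\nu$, as happens for the rogue waves of infinite order of the cubic equation \cite{BLM20}. We exclude both by the Wronskian device familiar from Nevanlinna theory and the Mason--Stothers theorem.

Theorems~\ref{thm:main} and~\ref{thm:shifts} are proved in Section~\ref{sec:large}. Appendix~\ref{app:trace} proves the version of the trace formula that we need, and Appendix~\ref{app:sol} proves Proposition~\ref{prop:breather}.

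\section{The spectral measure of an $L^2$ potential}\label{sec:data}

This section concerns \eqref{Lx} alone. The reflection $v(x)\mapsto\overline{v(-x)}$ exchanges $(a_-,b_-)(x)$ with $(a_+,b_+)(-x)$, so estimates for $m^-$ carry over to $m^+$. Since $m^-(x)$ depends only on $v$ to the left of $x$, and $m^+(x)$ only on $v$ to the right,
\[
a_-(x,\cdot)=a[v\one_{(-\infty,x)}],\qquad a_+(x,\cdot)=a[v\one_{(x,\infty)}].
\]

\subsection{Jost solutions}

Let $\calP$ be the class of products of a Schwartz function and the indicator function of an interval, bounded or not. For $v\in\calP$ the usual Volterra series shows that $M$ is continuous on $\overline{\C^+}$ and smooth on $\HH$, and that $a_\pm=1+O(\lam)$ at $0$. The coefficient matrices in \eqref{Lx} and \eqref{Lt} lie in $\mathfrak{su}(2)$ for $\lam>0$ and in $\mathfrak{su}(1,1)$ for $\lam<0$. Hence
\begin{equation}\label{unit}
|a_\pm(x,s)|^2+\sgn(s)|b_\pm(x,s)|^2=1,\qquad s\in\R .
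\end{equation}
On the interval where $v$ is smooth, the function $c=\zeta b_-+\frac i2\bar va_-$ satisfies
\[
a_-'=-\tfrac i2|v|^2a_-+vc,\qquad
c'=\bigl(2i\lam+\tfrac i2|v|^2\bigr)c+\bigl(\tfrac i2\bar v'+\tfrac14|v|^2\bar v\bigr)a_- .
\]
By Gronwall's inequality, $a_-$ and $c$ are bounded uniformly for $\Im\lam\ge0$. Solving the second equation for $2i\lam c$, inserting this in the first and integrating by parts, we get
\begin{equation}\label{large}
a_-=\exp\Bigl(-\frac i2\int_{-\infty}^x|v|^2\Bigr)+O(|\lam|^{-1}),\qquad b_-=O(|\lam|^{-1/2})
\end{equation}
as $\lam\to\infty$ in $\overline{\C^+}$. This is uniform in $x$ and over the potentials $\kappa v$, $0\le\kappa\le1$.

\begin{lemma}\label{lem:jost}
Let $v$ range over a bounded subset of $L^2$, and $\lam=s+iy$ over a sector $\delta\le\arg\lam\le\pi-\delta$.
\begin{itemize}
\item[(i)] $M$ is analytic in $\lam$. It is bounded and Lipschitz in $v$, uniformly in $(x,\lam)$.
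\item[(ii)] $|b_\pm(x,\lam)|\le C|\zeta|\int e^{-2y|x-x'|}|v(x')|\,dx'$.
\item[(iii)] Every solution of \eqref{Lx} obeys $|\psi(x)|\le Ce^{y|x-x_0|}|\psi(x_0)|$.
\item[(iv)] Uniformly for $v$ in compact subsets of $L^2$, $M\to I$ as $\lam\to0$, and
$M\to\diag\bigl(e^{-\frac i2\int_{-\infty}^x|v|^2},e^{-\frac i2\int_x^\infty|v|^2}\bigr)$ as $\lam\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
The vector $e^{i\lam x}\psi=(m_1,m_2)^T$ solves $m_1'=\zeta vm_2$ and $m_2'=2i\lam m_2-\zeta\bar vm_1$. Solving the second equation gives, for $x\ge x_0$,
\[
m_1(x)=m_1(x_0)+\zeta m_2(x_0)\int_{x_0}^xe^{2i\lam(x'-x_0)}v(x')\,dx'+\int_{x_0}^xK(x,z)m_1(z)\,dz,
\]
where $K(x,z)=-\lam\bar v(z)\int_z^xe^{2i\lam(x'-z)}v(x')\,dx'$. For $m^-$ one takes $x_0=-\infty$ and drops the middle term. Young's inequality gives $\int\sup_x|K(x,z)|\,dz\le|\lam|\|v\|_2^2/(2y)$. The Volterra series now yields (i)--(iii), as well as the bound
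\begin{equation}\label{volterra}
|m^\pm(x,\lam)|\le\Bigl(1+\frac{|\zeta|\,\|v\|_2}{2\sqrt y}\Bigr)\exp\Bigl(\frac{|\lam|\,\|v\|_2^2}{2y}\Bigr),\qquad\lam\in\C^+ .
\end{equation}
Part (iv) holds on $\calP$ and extends by (i).
\end{proof}

We will repeatedly use the sign condition
\begin{equation}\label{sign}
|\alpha|\le1\ \text{ on }(0,\infty),\qquad|\alpha|\ge1\ \text{ on }(-\infty,0).
\end{equation}
Call $\alpha\in H^\infty(\C^+)$ \emph{admissible} if it satisfies \eqref{sign} almost everywhere, is continuous up to the boundary near the arc $[-\infty,0]$ of the Riemann sphere, equals $1+O(\lam)$ at $0$, and equals a unimodular constant plus $O(1/\lam)$ at $\infty$. Its \emph{mass} is $-2$ times the increment of $\arg\alpha$ along the real axis from $0$ to $-\infty$. For $v\in\calP$ the function $a[v]$ is admissible. Its mass is $\|v\|_2^2$, because by \eqref{large} the difference of these two numbers for $\kappa v$ is a continuous function of $\kappa$ with values in $4\pi\mathbb Z$.

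\begin{lemma}\label{lem:trace}
An admissible $\alpha$ equals $\calA[Z,\nu]$ for a unique spectral pair with $Z$ carried by $\C^+$, and its mass is $\mu(\HH)$. With constants depending only on an upper bound for the mass,
\begin{equation}\label{horiz}
\int_{-R}^R\bigl|\log|\alpha(s+iy)|\bigr|\,ds\le CR,\qquad0<y\le R .
\end{equation}
Suppose also that $\beta\in H^\infty(\C^+)$ and $|\alpha|^2+\sgn(s)|\beta|^2=1$ almost everywhere on $\R$. Then $\log^+|\beta|$ obeys the bound \eqref{horiz} too, and
\begin{alignat}{2}
|(\alpha,\beta)|&\le e^{C\arg\lam},&\qquad&0<\arg\lam\le\pi/2,\label{quad1}\\
|B|\,|(1,\beta)|&\le e^{C(\pi-\arg\lam)}|\alpha|,&&\pi/2\le\arg\lam<\pi,\label{quad2}
\end{alignat}
where $B$ is the finite product of the $B_{\lam_j}$ with $\arg\lam_j\ge\pi/4$.
\end{lemma}

The proof is in Appendix~\ref{app:trace}. Both there and below we use the identity
\begin{equation}\label{arc}
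\log B_z(\lam)=i\int_{-\arg z}^{\arg z}\frac{\lam\,d\phi}{|z|e^{i\phi}-\lam},\qquad\arg\lam>\arg z .
\end{equation}
It says that an eigenvalue $z$ enters $\calA$ through the same kernel as $\nu$, once its mass $4\arg z$ is spread uniformly over the arc from $\bar z$ to $z$ through $|z|$.

\begin{lemma}\label{lem:limit}
Let $(Z_n,\nu_n)$ be spectral pairs with $\mu_n\to\mu$ narrowly on $\HH$ and $Z_n\to Z$ vaguely on $\HH'$. Then $\mu$ and $Z$ come from a spectral pair $(Z,\nu)$, and $\calA[Z_n,\nu_n]\to\calA[Z,\nu]$ on $\C^+$.
\end{lemma}

\begin{proof}
The limit $Z$ is a counting measure, and $\mu-4\arg(\cdot)Z$ is positive and vanishes on $\C^+$. Fix $\lam\in\C^+$ and $\delta\in(0,\arg\lam)$ such that $Z$ has no point of argument $\delta$. By tightness, the finitely many points of $Z_n$ with argument above $\delta$ converge to those of $Z$, and so do their factors $B_z(\lam)$. The rest of $\mu_n$ converges narrowly on the closed subset $\{\arg z\le\delta\}\cup(-\infty,0)$ of $\HH$. By \eqref{arc}, it contributes the exponential of the integral of a bounded continuous function on that set.
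\end{proof}

\subsection{Cutting a potential}

If $F$ is entire and satisfies \eqref{sign}, let $Z_F$ count its zeros in $\C^+$, put $d\nu_F=-2\log|F(s)|\,ds/(\pi s)$, and define $\mu_F$ by \eqref{mu}. This is a \emph{positive}, locally finite measure on $\HH$. For $F=a[v]$ with $v\in\calP$, we use the same notation for the measures of Lemma~\ref{lem:trace}.

\begin{lemma}\label{lem:add}
Let $\Omega$ be a relatively open subset of $\HH$. Let $G_n$ and $H_n$ be the functions $a$ of $L^2$-bounded sequences in $\calP$. Let $F_n$ be either of the same kind or entire with \eqref{sign}. Suppose that $f_n=F_nG_n/H_n$ satisfies
\[
\Re f_n>0\ \text{ on }(-\infty,0),\qquad\log|f_n|\to0\ \text{ in }L^1(K)\text{ for all compact }K\subset\Omega .
\]
Then $Z_{F_n}+Z_{G_n}-Z_{H_n}\to0$ vaguely on $\Omega\cap\HH'$, and $\mu_{F_n}+\mu_{G_n}-\mu_{H_n}\to0$ vaguely on $\Omega$.
\end{lemma}

\begin{proof}
Put $D_n=Z_{F_n}+Z_{G_n}-Z_{H_n}$. Let $\chi$ be smooth and compactly supported in $\Omega\cap\HH'$, with $\partial_y\chi=0$ on $\R$. Green's formula and the Cauchy--Riemann equations give
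\begin{equation}\label{green1}
\iint_{\C^+}\log|f_n|\,\Delta\chi=2\pi\int\chi\,dD_n+\int_{-\infty}^0\partial_s\chi\,\arg f_n\,ds,
\end{equation}
where $|\arg f_n|<\pi/2$. By the trace formula the $Z_{H_n}$ are uniformly bounded on compact subsets of $\HH'$. Taking $\chi\ge0$ shows the same for $Z_{F_n}+Z_{G_n}$ on $\Omega\cap\HH'$.

Pass to any subsequence on which $D_n\to D$ vaguely and $\arg f_n\to\vartheta$ weak-$*$ in $L^\infty$. Then $D$ is a locally finite sum of point masses with integer weights. By \eqref{green1}, $D$ vanishes on $\C^+$ and $2\pi D=\vartheta'$ on the negative axis. A function with $|\vartheta|\le\pi/2$ cannot jump by a nonzero multiple of $2\pi$, so $D=0$. This proves the first claim.

For each of our functions $F$ and every smooth $\chi$ with compact support in $\HH$,
\begin{equation}\label{green2}
\iint_{\C^+}\log|F|\,\Delta(y\chi)=2\pi\int y\chi\,dZ_F+\frac\pi2\int s\chi\,d\nu_F .
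\end{equation}
For entire $F$ this is Green's formula. For $\calA[Z,\nu]$ it follows by superposition from Green's formula for $\log|B_z|$ and for the Poisson kernel. Let $\varphi$ be smooth with compact support in $\Omega$. If the support avoids the negative axis, then $\chi=2\varphi\arg\lam/(\pi y)$ is smooth, and the right side of \eqref{green2} is $\int\varphi\,d\mu_F$. If it avoids the positive axis, then $\chi=2\varphi\,(\arg\lam-\pi)/(\pi y)$ is smooth, and the right side is $\int\varphi\,d\mu_F-4\pi\int\varphi\,dZ_F$. A partition of unity and the first claim give the second claim for smooth test functions. The measures are positive and the $\mu_{H_n}$ are bounded, so it extends to continuous ones.
\end{proof}

Points $x_n$ are called \emph{quiet} for a bounded sequence $v_n$ in $L^2$ if $v_n(\cdot+x_n)\to0$ in $L^2_\loc$. By Lemma~\ref{lem:jost}(ii), this implies $b_\pm[v_n](x_n,\cdot)\to0$ on $\C^+$.

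\begin{lemma}\label{lem:cut}
Let $v_n\in\calP$ be bounded in $L^2$, and suppose that $b_\pm[v_n](x_n,\cdot)\to0$ on $\C^+$. Put $v_n^-=v_n\one_{x<x_n}$ and $v_n^+=v_n\one_{x>x_n}$. Then
\[
\mu[v_n]-\mu[v_n^-]-\mu[v_n^+]\to0,\qquad Z[v_n]-Z[v_n^-]-Z[v_n^+]\to0
\]
vaguely on $\HH$ and $\HH'$ respectively.
\end{lemma}

\begin{proof}
We have $a/(a_-a_+)=1-b_-b_+/(a_-a_+)$, which has positive real part on the negative axis by \eqref{unit}. By Montel's theorem, every subsequence has a further one along which $a[v_n^\pm]\to A_\pm$ locally uniformly in $\C^+$. Then $a[v_n]\to A_-A_+$. By \eqref{horiz} these limits are not identically zero, so the logarithms of the moduli converge in $L^1_\loc(\C^+)$. By \eqref{horiz} again, they converge in $L^1$ on bounded sets. Now apply Lemma~\ref{lem:add}.
\end{proof}

\subsection{Extension to $L^2$}

\begin{proof}[Proof of Theorem~\ref{thm:data}]
Let $v_n\in\calP$ converge to $v$ in $L^2$.

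\emph{Step 1: $\mu[v_n]$ and $Z[v_n]$ converge vaguely.}
For fixed $R$, the functions $a[v_n\one_{[-R,R]}]$ are entire and converge locally uniformly on $\C$. The limit has no zeros on the negative axis. So their measures $Z$ converge by Hurwitz's theorem, and then their measures $\mu$ converge by \eqref{green2}. If $R_n\to\infty$, the points $\pm R_n$ are quiet and the mass of $v_n$ outside $[-R_n,R_n]$ tends to zero. Lemma~\ref{lem:cut}, applied along arbitrary subsequences, therefore gives
\[
\lim_{R\to\infty}\limsup_{n\to\infty}\Bigl|\int\varphi\,d\mu[v_n]-\int\varphi\,d\mu[v_n\one_{[-R,R]}]\Bigr|=0,\qquad\varphi\in C_c(\HH),
\]
and likewise for $Z$. Hence both sequences are vaguely Cauchy.

\emph{Step 2: the eigenvalues of argument at least $\pi/4$ stay in a compact subset of $\HH$.}
Suppose that, along a subsequence, $v_n$ has such an eigenvalue with modulus $\rho_n$ tending to $0$ or $\infty$. The potential $\tilde v_n(x)=\rho_n^{-1/2}v_n(x/\rho_n)$ satisfies $M[\tilde v_n](\rho_nx,\lam)=M[v_n](x,\rho_n\lam)$. It thus has an eigenvalue on the arc $|\lam|=1$, $\arg\lam\ge\pi/4$. Choose finitely many points that divide $\R$ into intervals on which $v$ has mass less than $1$. By Lemma~\ref{lem:jost}(iv), Lemma~\ref{lem:cut} applies to $\tilde v_n$ at each of the rescaled points in turn. For large $n$ no piece has an eigenvalue of argument above $1/4$, by the trace formula. This contradicts the additivity of $Z$.

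\emph{Step 3: the measures $\mu[v_n]$ are tight on $\HH$.}
Let $B_n$ be the product of the factors $B_z$ over the eigenvalues in Step 2, whose number is bounded. Let $\tilde\mu_n$ be the rest of $\mu[v_n]$, with each eigenvalue spread over its arc. By \eqref{arc},
\[
\frac{a[v_n](iy)}{B_n(iy)}=e^{g_n(y)},\qquad g_n(y)=\frac i2\int\frac{iy}{w-iy}\,d\tilde\mu_n(w).
\]
By Step 2 and Lemma~\ref{lem:jost}(iv), $e^{g_n}$ tends to unimodular limits as $y\to0$ and $y\to\infty$, uniformly in $n$. Since $g_n$ is continuous on $[0,\infty]$, it too converges uniformly in $n$ at both ends. The measure $\tilde\mu_n$ is invariant under conjugation, so
\[
-2\Im g_n(y)=\int\Re\frac{y^2}{y^2+w^2}\,d\tilde\mu_n(w).
\]
On its support $\Re w^2\ge0$. The integrand therefore lies in $[0,1]$, and it is at least $\frac12$ exactly when $|w|\le y$. It follows that
\[
\tilde\mu_n(|w|\le y)\le4|g_n(y)|,\qquad\tilde\mu_n(|w|\ge y)\le4|g_n(y)-g_n(\infty)|,
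\]
which proves tightness.

\emph{Step 4: conclusion.}
The limits do not depend on the approximating sequence, as one sees by interlacing two sequences. The topologies are metrizable, so the extension is continuous. Lemma~\ref{lem:limit} gives \eqref{trace}. Schwartz solutions conserve $a$, hence $(Z,\nu)$, and conservation in $L^2$ follows from (W). If $v\in L^1\cap L^2$, we may take $v_n\to v$ in $L^1$ as well. Then $a[v_n]$ converges locally uniformly on $\overline{\C^+}$, and by \eqref{sign} no zeros approach the negative axis.

Finally, let $\xi<0$. The zeros of $a$ do not accumulate at $\xi$, so \eqref{trace} gives $y\log|a(\xi+iy)|\to|\xi|\nu(\{\xi\})/2$ as $y\downarrow0$. The transfer matrix of \eqref{Lx} across $[-R,R]$ is bounded near $\xi$, so $|a|\le C_R|m^-(-R)|\,|m^+(R)|$ there. By \eqref{volterra}, applied to the two tails of $v$, we get $\nu(\{\xi\})\le\int_{|x|>R}|v|^2$. Let $R\to\infty$.
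\end{proof}

\begin{corollary}\label{cor:cut}
Let a bounded sequence $v_n$ in $L^2$ be cut into pieces at a fixed number of quiet sequences of points. Then $\mu[v_n]$ minus the sum of the measures $\mu$ of the pieces tends to zero vaguely, and the same holds for $Z$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:data}, replacing each $v_n$ by a sufficiently close Schwartz function changes all the measures by $o(1)$. Apply Lemma~\ref{lem:cut} at each cut.
\end{proof}

By continuity, the spectral pair is invariant under translations, constant phase rotations, and the reflection $v(x)\mapsto\overline{v(-x)}$.

\section{Transport of the spectral measure and limit profiles}\label{sec:prop}

From now on $u$ is a solution with $u_0\in L^2$, and $a,Z,\nu,\mu$ are the data of $u_0$. The symmetry $u(x,t)\mapsto\overline{u(-x,-t)}$ preserves these data and inverts the norming constants. So it suffices to consider $t\to+\infty$.

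Let $\theta(x,t,\lam)=\lam x+2\lam^2t$. For a Schwartz solution, $M[u(t)](x,\lam)e^{-i\theta\sigma_3}$ solves both \eqref{Lx} and \eqref{Lt} \cite{KN78}. Let $\Phi$ be the transfer matrix of this compatible system from $(x^0,0)$ to $(x,t)$. Marking values at $(x^0,0)$ by a superscript $0$, we have
\begin{equation}\label{Phi}
\Phi M^0=Me^{-i\theta\sigma_3},\qquad\theta=\theta(x-x^0,t,\lam).
\end{equation}
The matrix $\Phi$ has determinant one and is entire in $\zeta$. Its diagonal entries are even in $\zeta$, hence entire in $\lam$. It lies in $SU(2)$ for $\lam>0$ and in $SU(1,1)$ for $\lam<0$.

\subsection{Transport across a ray}

\begin{lemma}\label{lem:subh}
Let $F_n$ be analytic on an open rectangle $I\times(0,h)$ and converge locally uniformly to $F\not\equiv0$. Suppose that $\sup_{n,y}\int_I\log^+|F_n(s+iy)|\,ds<\infty$. Then $\log|F_n|\to\log|F|$ in $L^1(I'\times(0,h/2))$ for every compact interval $I'\subset I$.
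\end{lemma}

\begin{proof}
Choose $\chi\in C^2_c(I)$, nonnegative and positive on $I'$, with $\chi''+k^2\chi\ge0$ for some $k>0$. One arch of a rescaled $\cos^4$ will do. By subharmonicity, $J_n(y)=\int\chi\log|F_n|\,ds$ satisfies
\[
J_n''-k^2J_n\ge-\int(\chi''+k^2\chi)\log|F_n|\,ds\ge-C
\]
in the sense of distributions. For $y<y_1<y_2$, the maximum principle for $\tilde J_n=J_n-C/k^2$ gives
\[
\tilde J_n(y_1)\sinh k(y_2-y)\le\tilde J_n(y)\sinh k(y_2-y_1)+\tilde J_n(y_2)\sinh k(y_1-y).
\]
Take $y_1>h/2$ such that $F$ has no zero at height $y_1$. Then $J_n(y_1)$ is bounded below and $J_n(y_2)$ is bounded above. So $J_n(y)$ is bounded below, uniformly for $y<y_1$. Hence $\int_{I'}|\log|F_n||\,ds$ is uniformly bounded for $y<y_1$, and the convergence in $L^1_\loc$ extends to the bottom edge.
\end{proof}

\begin{proposition}\label{prop:transport}
Let $t_n\to+\infty$, let $x_n$ be quiet for $u(t_n)$, and suppose that $-x_n/(4t_n)\to\xi\in\R$. Then
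\begin{align*}
\mu[u(t_n)\one_{x>x_n}]&\to0\quad\text{vaguely on }\HH\cap\{\Re\lam>\xi\},\\
\mu[u(t_n)\one_{x<x_n}]&\to0\quad\text{vaguely on }\HH\cap\{\Re\lam<\xi\}.
\end{align*}
\end{proposition}

\begin{proof}
By (W) and Theorem~\ref{thm:data}, there are Schwartz solutions $u_n$ such that $u_n(0)\to u_0$ and $u_n(t_n)-u(t_n)\to0$ in $L^2$, and such that replacing $u$ by $u_n$ changes the two measures by $o(1)$. We work with $u_n$ and omit the index $n$ on its Jost functions.

Let $\Omega=\HH\cap\{\Re\lam>\xi\}$. Use \eqref{Phi} from $(\sqrt{t_n},0)$ to $(x_n,t_n)$, and put $F_n=\Phi_{11}e^{i\theta}$. This function is entire and satisfies \eqref{sign}. The $(1,1)$ entry of $a\Phi=Me^{-i\theta\sigma_3}\adj M^0$ and the $(2,2)$ entry of $M^0=\Phi^{-1}Me^{-i\theta\sigma_3}$ give
\begin{equation}\label{two}
aF_n=a_-a_+^0-b_+b_-^0e^{2i\theta},\qquad
\frac{a_+^0}{F_na_+}=1-\frac{\Phi_{21}b_+}{\Phi_{11}a_+}.
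\end{equation}
On the negative axis $|\Phi_{21}|<|\Phi_{11}|$ and $|b_+|<|a_+|$. So $f_n=F_na_+/a_+^0$ has positive real part there.

We have $\Im\theta=4t_ny\,(s-\xi_n)$ with $\xi_n\to\xi$. Thus $|e^{2i\theta}|\le1$ on any compact subset of $\Omega$ once $n$ is large. The mass of $u_n(0)$ on $(\sqrt{t_n},\infty)$ tends to zero, so $a^0_+\to1$ on $\C^+$. Since $x_n$ is quiet, $b_\pm\to0$. Pass to a subsequence on which $a_\pm\to A_\pm$, so that $a\to A_-A_+\not\equiv0$. By the first identity in \eqref{two}, $F_n\to1/A_+$ locally uniformly in $\Omega\cap\C^+$ away from the zeros of $A_-A_+$. By the maximum principle, $F_n$ converges near those zeros as well.

The same identity and Lemma~\ref{lem:trace} bound the horizontal integrals of $\log^+|F_n|$ on compact subsets of $\Omega$. Lemma~\ref{lem:subh} and \eqref{horiz} therefore give $\log|f_n|\to0$ in $L^1$ on these sets. By Lemma~\ref{lem:add},
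\[
\mu_{F_n}+\mu[u_n(t_n)\one_{x>x_n}]-\mu[u_n(0)\one_{x>\sqrt{t_n}}]\to0\quad\text{vaguely on }\Omega .
\]
The total mass of the third measure tends to zero, and the first two are positive. So both tend to zero. The argument applies to every subsequence, which proves the first claim.

For the second claim, start from $(-\sqrt{t_n},0)$ and put $F_n=\Phi_{22}e^{-i\theta}$. Then
\[
aF_n=a_+a_-^0-b_-b_+^0e^{-2i\theta},\qquad
\frac{a_-^0}{F_na_-}=1-\frac{\Phi_{12}b_-}{\Phi_{22}a_-},
\]
and the same argument works on $\HH\cap\{\Re\lam<\xi\}$.
\end{proof}

\begin{corollary}\label{cor:law}
For every bounded continuous $\varphi$,
\[
\lim_{t\to+\infty}\int\varphi\Bigl(-\frac x{4t}\Bigr)|u(x,t)|^2\,dx=\int_\HH\varphi(\Re\lam)\,d\mu(\lam).
\]
\end{corollary}

\begin{proof}
Let $t_n\to+\infty$, and let $\xi$ satisfy $\mu(\Re\lam=\xi)=0$. Place $\lfloor t_n^{1/4}\rfloor$ adjacent intervals of length $t_n^{1/4}$ immediately to one side of $-4\xi t_n$. One of them carries mass $O(t_n^{-1/4})$, and its midpoint $x_n$ is quiet. Corollary~\ref{cor:cut} and Proposition~\ref{prop:transport} give
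\[
\liminf\int_{x>x_n}|u(t_n)|^2\ge\mu(\Re\lam<\xi),\qquad\liminf\int_{x<x_n}|u(t_n)|^2\ge\mu(\Re\lam>\xi).
\]
The two integrals add up to $\mu(\HH)$, and so do the two lower bounds. Hence both integrals converge to their bounds. As $x_n$ may be taken on either side of $-4\xi t_n$, the mass on $\{x>-4\xi t_n\}$ tends to $\mu(\Re\lam<\xi)$. Thus the distribution functions converge at all continuity points, and the total masses agree.
\end{proof}

\subsection{Limit profiles}

We need the matrix $\Phi$ for the $L^2$ solution itself.

\begin{lemma}\label{lem:Phi}
Fix $(x,t)$ and define $\Phi$ by \eqref{Phi} with $x^0=0$. Then $\Phi$ is analytic in $\C^+$ and bounded near each point of $(0,\infty)$. In particular, at each nonreal eigenvalue the Jost functions of $u(t)$ satisfy
\begin{equation}\label{norming}
m^-(x,\lam_j)=c_je^{2i\theta(x,t,\lam_j)}m^+(x,\lam_j).
\end{equation}
\end{lemma}

\begin{proof}
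Approximate $u$ by Schwartz solutions $u_k$. Their matrices $\Phi_k$ converge to $\Phi$ locally uniformly in $\C^+$ off the zeros of $a$, hence on all of $\C^+$. By \eqref{quad1}, $\|\Phi_k\|\le C/|a[u_k]|$ on bounded subsets of the first quadrant. On $\C\setminus(-\infty,0]$ the function $\log\|\Phi_k\|$ is subharmonic. It is also invariant under conjugation, since $\Phi_k(\bar\lam)$ is the inverse of the adjoint of $\Phi_k(\lam)$ and $\det\Phi_k=1$. The sub-mean value inequality and \eqref{horiz} bound it near each point of $(0,\infty)$, uniformly in $k$. For \eqref{norming}, apply \eqref{Phi} to $(1,-c_j)^T$.
\end{proof}

\begin{proposition}\label{prop:profile}
Suppose that $t_n\to+\infty$, $-x_n/(4t_n)\to\xi$, and $u(\cdot+x_n,t_n)\to U$ in $L^2_\loc$. Then either $U=0$ or $U$ is a breather with $\xi(U)=\xi$.
\end{proposition}

\begin{proof}
\emph{Step 1: $\mu[U]$ is carried by the line $\Re\lam=\xi$.}
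Choose $R_n\to\infty$ so slowly that $R_n=o(t_n)$ and $u(\cdot+x_n,t_n)\one_{[-2R_n,2R_n]}\to U$ in $L^2$. The points $x_n\pm R_n$ are quiet. They cut $u(t_n)$ into a left tail, a window and a right tail. By Corollary~\ref{cor:cut} the sum of the three spectral measures tends to $\mu$ vaguely. Its total mass is $\mu(\HH)$, so the convergence is narrow and each summand is tight. Along a subsequence, the data of the left and right tails converge to spectral pairs $(Z_-,\nu_-)$ and $(Z_+,\nu_+)$. With $A_\pm=\calA[Z_\pm,\nu_\pm]$, we have
\begin{equation}\label{three}
\mu=\mu_-+\mu[U]+\mu_+,\qquad Z=Z_-+Z[U]+Z_+,\qquad a=A_-\,a[U]\,A_+ .
\end{equation}
Proposition~\ref{prop:transport} at $x_n\pm R_n$ and Corollary~\ref{cor:cut} give
\begin{equation}\label{sides}
\mu_-+\mu[U]=0\ \text{ on }\{\Re\lam<\xi\},\qquad\mu[U]+\mu_+=0\ \text{ on }\{\Re\lam>\xi\}.
\end{equation}

We also record the limit of the Jost functions $m_n^\pm=m^\pm[u(t_n)](x_n,\cdot)$. At $x_n-R_n$ the vector $m^-$ tends to $(A_-,0)^T$, by Lemma~\ref{lem:limit} and quietness. Propagate it to $x_n$ using Lemma~\ref{lem:jost}(i) and (iii), and argue symmetrically for $m^+$. With $m_U^\pm=m^\pm[U](0,\cdot)$, this gives
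\begin{equation}\label{mlimit}
m_n^\pm\to A_\pm m_U^\pm\quad\text{locally uniformly in }\C^+ .
\end{equation}

\emph{Step 2: a Wronskian.}
Write $m_0^\pm=m^\pm[u_0](0,\cdot)$, and let $\Phi_n,\theta_n$ correspond to $(x_n,t_n)$ as in Lemma~\ref{lem:Phi}. For a constant row vector $p$ and column vector $q$, equation \eqref{Phi} gives
\[
g_n:=a\,e^{i\theta_n}p\,\Phi_nq=f_n+h_ne^{2i\theta_n},
\]
where $f_n=(pm_n^-)\det(q,m_0^+)$ and $h_n=(pm_n^+)\det(m_0^-,q)$. The exponential cancels in the following expression, in which primes denote $\partial_\lam$:
\begin{equation}\label{W}
W_n:=f_n'h_n-f_nh_n'-2i\theta_n'f_nh_n=g_n'h_n-g_n\,(h_n'+2i\theta_n'h_n).
\end{equation}
Since $\theta_n'/t_n\to4(\lam-\xi)$, it follows from \eqref{mlimit} that
\begin{equation}\label{Wlimit}
\frac{W_n}{t_n}\to W:=-8i(\lam-\xi)A_-A_+\Pi,\qquad
\Pi=(pm_U^-)(pm_U^+)\det(q,m_0^+)\det(m_0^-,q),
\end{equation}
locally uniformly in $\C^+$.

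Let $z\in\C^+$ be a zero of $a$ of order $k$. Then $g_n$ vanishes to order at least $k$ at $z$. By \eqref{W}, $W_n$ and hence $W$ vanish to order at least $k-1$. Jost vectors are never zero, so we can choose $p,q$ with $\Pi(z)\ne0$. Then $A_-A_+$ vanishes to order at least $k-1$ at $z$. By \eqref{three}, all zeros of $a[U]$ are simple.

\emph{Step 3: $\nu[U]=0$.}
By Step 1, $\nu[U]$ is at most an atom at $\xi$. For $\xi\le0$ this is excluded by Theorem~\ref{thm:data}, so let $\xi>0$. Put $\eta=\xi/4$ and $D=\{|\lam-\xi-i\eta|<\eta\}$. For $f$ bounded and analytic in $D$, set
\[
\tau(f)=-\limsup_{y\downarrow0}y\log|f(\xi+iy)|\ge0 .
\]
In the variable $-1/(\lam-\xi)$, the disk $D$ is a half-plane and $-\tau$ is the mean type. Hence $\tau(fg)=\tau(f)+\tau(g)$, and $\tau$ can be read off from the Nevanlinna factorization \cite[Theorems 9 and 10]{dB68}. For any spectral pair this gives
\begin{equation}\label{tau}
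\tau(\calA[Z,\nu])=\xi\,\nu(\{\xi\})/2 .
\end{equation}

We first choose $p,q$ with $\tau(\Pi)=0$. For $v\in L^2$, the linear functionals $p$ with $\tau(p\,m^+[v](0,\cdot))>0$ form a subspace. Suppose that it is the whole space. Then $|m^+(0,\xi+iy)|\le e^{-c/y}$ for some $c>0$ and all small $y$. The transfer matrix across $[0,R]$ is bounded near $\xi$, so $\tau(a_+(R,\cdot))\ge c$ for every $R$. But \eqref{tau} gives $\tau(a_+(R,\cdot))\le\frac\xi2\int_R^\infty|v|^2$, a contradiction. So the subspace is proper, and the same holds for $m^-$. Applying this to $U$ and $u_0$, we find that $\tau(\Pi)=0$ for all $p$ and $q$ outside finitely many lines.

Let $E(\lam)=\exp(-i\tau(a)/(\lam-\xi))$. Up to a unimodular constant, $a/E$ is $\calA[Z,\nu]$ with the atom at $\xi$ removed, so it is bounded in the first quadrant. By Lemma~\ref{lem:Phi}, for each fixed $n$ the function $g_n/E$ is bounded on the part of a neighborhood of $\overline D$ lying in $\C^+$. On $\overline D$ we have $y\ge|\lam-\xi|^2/(2\eta)$. Cauchy's estimate, \eqref{quad1} and the two expressions in \eqref{W} give, on $\overline D\setminus\{\xi\}$,
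\[
|\lam-\xi|^2|W_n|\le Ct_n,\qquad|\lam-\xi|^2|W_n|\le C_n|E|,
\]
with $C$ independent of $n$. By the second bound, $(\lam-\xi)^2W_n/E$ is bounded in $D$. On $\partial D\setminus\{\xi\}$ the modulus of $E$ is constant, so by the first bound this function is $O(t_n)$ there. The maximum principle for bounded functions yields
\[
|\lam-\xi|^2|W_n|\le C't_n|E|\quad\text{in }D,
\]
now with $C'$ independent of $n$. Divide by $t_n$ and use \eqref{Wlimit} to obtain $\tau(A_-A_+)=\tau(W)\ge\tau(a)$. By \eqref{three}, $\tau(a[U])=0$, and \eqref{tau} shows that $\nu[U]$ has no atom at $\xi$.
\end{proof}

\section{Large-time asymptotics for $L^2$ solutions}\label{sec:large}

We now combine Proposition~\ref{prop:profile} with a profile decomposition of the standard kind (compare \cite{Ge98}). The remaining issue is to show that the profiles use up all the eigenvalues.

\subsection{Resolution into breathers}

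\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t_n\to+\infty$ and $v_n=u(t_n)$. We first prove the theorem along a subsequence.

\emph{Step 1: extraction of profiles.}
Suppose that sequences $x_n^1,\dots,x_n^k$ have been chosen, where $k\ge0$. Let $\delta_k$ be the supremum of $\|U\|_2$ over all subsequential $L^2_\loc$ limits $U$ of $v_n(\cdot+x_n)$ with $|x_n-x_n^l|\to\infty$ for $l\le k$. If $\delta_k=0$, stop. Otherwise pass to a subsequence and choose such a sequence $x_n^{k+1}$ whose limit $U^{k+1}$ has norm at least $\delta_k/2$. A diagonal argument gives $K\le\infty$ nonzero profiles with $\sum\|U^k\|_2^2\le\|u_0\|_2^2$. In particular $\delta_k\to0$ if $K=\infty$. By the precompactness of translates,
\begin{equation}\label{quiet}
\text{if $|x_n-x_n^k|\to\infty$ for every $k$, then $x_n$ is quiet.}
\end{equation}
By Corollary~\ref{cor:law}, $x_n^k/t_n$ is bounded for each $k$. By Proposition~\ref{prop:profile}, $U^k$ is a breather and $-x_n^k/(4t_n)\to\xi(U^k)$.

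Put $S_k=U^k(\cdot-x_n^k)$. Choose finite $K_n\uparrow K$ and $R_n\to\infty$ so slowly that the intervals $J_n^k=[x_n^k-R_n,x_n^k+R_n]$, $k\le K_n$, are disjoint and
\begin{equation}\label{slow}
\sum_{k\le K_n}\|v_n\one_{J_n^k}-S_k\|_2\to0,\qquad
\max_{k\le K_n}\sup_{x\in J_n^k}\Bigl|\frac x{t_n}+4\xi(U^k)\Bigr|\to0 .
\end{equation}
Let $J_n$ be the union of these intervals, and let $r_n=v_n-\sum_{k\le K_n}S_k$. Then $\|r_n-v_n\one_{\R\setminus J_n}\|_2\to0$. Property (iii) follows from \eqref{slow} and the Cauchy--Schwarz inequality. By \eqref{quiet}, every sequence of points outside the interior of $J_n$ is quiet. Hence $\|r_n\|_\uloc\to0$.

If $u_0\in H^1$, weak lower semicontinuity gives $\sum\|U^k\|_{H^1}^2\le\sup_t\|u(t)\|_{H^1}^2$. We may then also require $\sum_{k\le K_n}\|U^k\|_{H^1(|x|>R_n)}\to0$. This makes $r_n$ bounded in $H^1$, and so $\|r_n\|_\infty^2\le C\|r_n\|_\uloc\|r_n\|_{H^1}\to0$. This proves (i).

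\emph{Step 2: $Z=\sum_kZ[U^k]$.}
Let $\eps>0$, and take a finite $m\le K$ with $\sum_{k>m}\|U^k\|_2^2<\eps$. Cut $v_n$ at the endpoints of $J_n^1,\dots,J_n^m$. The function $x\mapsto\int_{-\infty}^x|v_n|^2\one_{\R\setminus J_n}$ is continuous, and constant on each $J_n^k$. So we can add at most $\|u_0\|_2^2/\eps$ cuts outside the interior of $J_n$, in such a way that it increases by at most $\eps$ across each piece. All these cuts are quiet.

Apart from the $m$ windows $J_n^k$, each piece has mass at most $2\eps+o(1)$. By \eqref{trace}, it has no eigenvalue of argument above $\eps$ when $n$ is large. Corollary~\ref{cor:cut} and Theorem~\ref{thm:data} give $Z\ge\sum_{k\le m}Z[U^k]$, with equality on $\{\arg\lam>\eps\}$. Letting $\eps\to0$ proves the claim. Since $\nu[U^k]=0$, property (ii) follows.

By \eqref{slow} and the claim,
\[
\int_{J_n}\varphi\Bigl(-\frac x{4t_n}\Bigr)|v_n|^2\,dx\to\sum_k\varphi(\xi(U^k))\|U^k\|_2^2=\sum_j4\arg\lam_j\,\varphi(\Re\lam_j).
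\]
Subtracting this from the limit in Corollary~\ref{cor:law} gives (iv).

\emph{Step 3: all times.}
Consider finite families of breathers with $\sum Z[S_k]\le Z$. For such a family and a time $t$, define the error as the sum of four quantities: the norm of $r$ in (i), the difference of the two sides in (ii), the expression in (iii), and the distance between the two measures in (iv) in a metric for narrow convergence. By Steps 1 and 2, every sequence $t_n\to+\infty$ has a subsequence along which the infimum of the error tends to zero. So the infimum tends to zero as $t\to+\infty$. For each $t$, choose a family whose error is within $1/t$ of the infimum.
\end{proof}

\subsection{Limiting parameters and stability}

\begin{proof}[Proof of Theorem~\ref{thm:shifts}]
Let $t_n\to+\infty$ and $x_n=-4\xi t_n$. For the eigenvalues on the line $\Re\lam=\xi$, the numbers $e^{2i\theta(x_n,t_n,\lam_j)}$ have modulus one. Pass to a subsequence on which they converge to limits $\omega_j$ and $u(\cdot+x_n,t_n)\to U$ in $L^2_\loc$. By \eqref{norming} and \eqref{mlimit},
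\[
A_-(\lam_j)\,m_U^-(\lam_j)=c_j\omega_jA_+(\lam_j)\,m_U^+(\lam_j).
\]
So $A_-(\lam_j)$ and $A_+(\lam_j)$ are both zero or both nonzero. The first alternative would make $\lam_j$ a multiple zero of $a=A_-a[U]A_+$. Hence $\lam_j$ is an eigenvalue of $U$.

Since $\mu$ has no atom at $\xi$, the measure $\mu[U]$ is all of $\mu$ on the line. By \eqref{three} and \eqref{sides}, $A_-=A_>$ and $A_+=A_<$. By Propositions~\ref{prop:profile} and~\ref{prop:breather}, $U$ is the classical soliton with norming constants $c_j^+\omega_j$, or zero if the line has no eigenvalue. The function $S_\xi^+(\cdot+x_n,t_n)$ has norming constants $c_j^+e^{2i\theta(x_n,t_n,\lam_j)}$, so it converges to $U$ in $L^2$.

Now let $|x_n'-x_n|\to\infty$ with $x_n'-x_n=o(t_n)$. A nonzero limit $U'$ of $u(\cdot+x_n',t_n)$ would have an eigenvalue on the line, while Corollary~\ref{cor:cut} gives $Z[U]+Z[U']\le Z$. This is impossible, so $x_n'$ is quiet. The first assertion follows along the subsequence, hence for all times. Under the hypothesis of the second assertion, the profiles just found exhaust $Z$. The same argument then shows that every sequence of points receding from all their centers is quiet.
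\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stab}]
We have $Z[Q_z]=\delta_z$ and $\nu[Q_z]=0$. For $z\in\C^+$ this follows from Proposition~\ref{prop:breather}(i), applied to the classical one-soliton. For $z<0$ it follows from the continuity of $z\mapsto Q_z$ in $L^2$. By Theorem~\ref{thm:data}, a nearby $u_0$ has an eigenvalue $z'$ close to $z$, and the rest of $\mu$ has mass less than $2\pi$. So $z'$ is simple and is the only eigenvalue with negative real part.

For large $|t|$, the breather carrying $z'$ in Theorem~\ref{thm:main} is therefore of the form $e^{i\gamma(t)}Q_{z'}(\cdot-x(t))$. Since $|Q_{z'}|>0$, part (iii) of that theorem gives the asymptotics of $x(t)$ and the asserted convergence in $L^1_\loc$. Precompactness upgrades it to $L^2_\loc$.
\end{proof}

\appendix

\section{The Trace Formula}\label{app:trace}

For Schwartz potentials the first statement of Lemma~\ref{lem:trace} is in \cite{HKV23}. We need it for truncated potentials and for the functions of Appendix~\ref{app:sol}, so we give the proof.

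\begin{proof}[Proof of Lemma~\ref{lem:trace}]
The function $\alpha$ is continuous and nonzero near $[-\infty,0]$. So its canonical factorization in $H^\infty$ has no factor $e^{ih\lam}$, and its zeros and its singular measure $\varsigma$ lie in a compact subset of $\overline{\C^+}\setminus(-\infty,0]$. Put
\[
d\nu=\frac2{\pi s}\bigl(d\varsigma-\log|\alpha(s)|\,ds\bigr).
\]
This measure is positive by \eqref{sign}. It is finite because $\log|\alpha(s)|$ is $O(|s|)$ at $0$ and $O(1/|s|)$ at $\infty$. The Blaschke condition gives $\sum\arg\lam_j<\infty$. Normalized by $\alpha(0)=1$, the factorization reads $\alpha=\calA[Z,\nu]$, and it is unique.

Some sector $\arg\lam\ge\pi-2\delta$ is free of zeros, so the increment of $\arg\alpha$ can be computed on the ray $\arg\lam=\pi-\delta$. There \eqref{arc} gives $\log\alpha=\frac i2\int\lam(w-\lam)^{-1}d\tilde\mu(w)$, where $\tilde\mu$ has total mass $\mu(\HH)$. By dominated convergence this runs from $0$ to $-\frac i2\mu(\HH)$. So the mass of $\alpha$ is $\mu(\HH)$.

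Next,
\begin{equation}\label{logmod}
\log|\alpha(\lam)|=\sum_j\log\Bigl|\frac{\lam-\lam_j}{\lam-\bar\lam_j}\Bigr|-\int\frac{wy}{2|w-\lam|^2}\,d\nu(w).
\end{equation}
Over a whole horizontal line, the absolute value of the $j$th term has integral $2\pi\min(y,\Im\lam_j)\le2\pi|\lam_j|\arg\lam_j$, and that of the last kernel has integral $\pi|w|/2$. We use these values when $|\lam_j|,|w|\le4R$. For larger $|\lam_j|$ and $|w|$, the two expressions are $O(\arg\lam_j)$ and $O(1)$ on $|s|,y\le R$. This proves \eqref{horiz}.

The subharmonic function $\log|(\alpha,\beta)|$ is bounded above. It vanishes on the positive axis and is at most $\frac12\log2+\log|\alpha|$ on the negative axis. Therefore
\[
\log|(\alpha,\beta)|\le\frac{\log2}{2\pi}\arg\lam+\int_{-\infty}^0\frac{|w|y}{2|w-\lam|^2}\,d\nu(w).
\]
This gives the bound on $\log^+|\beta|$. It also gives \eqref{quad1}, since $|w-\lam|^2\ge2|w||\lam|$ for $w<0$ and $\Re\lam\ge0$.

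Finally, $B\,(1,\beta)/\alpha$ is bounded and analytic in the second quadrant, and has norm one on the negative axis. On the imaginary axis $|\alpha/B|\ge e^{-C}$ by \eqref{arc}, and $|\beta|\le C$ by \eqref{quad1}. Comparison with the harmonic function $C(\pi-\arg\lam)$ proves \eqref{quad2}.
\end{proof}

\section{Reflectionless potentials}\label{app:sol}

This appendix uses only Section~\ref{sec:data} and Appendix~\ref{app:trace}. We write $f^*(\lam)=\overline{f(\bar\lam)}$ and $b_\pm=\zeta\beta_\pm$. For a potential $S$, equation \eqref{Lx} becomes
\begin{equation}\label{ode}
\partial_x\beta_+=-2i\lam\beta_++Sa_+,\qquad\partial_xa_+=-\lam\bar S\beta_+ .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:breather}]
Since $\nu[S]=0$, the function $a$ is a Blaschke product. Its zeros can accumulate only at $\xi=\xi(S)$, and only if $N=\infty$, in which case $\xi>0$. By Theorem~\ref{thm:data}, the bounds \eqref{quad1} and \eqref{quad2} pass from $\calP$ to the pairs $(a_\pm,b_\pm)(x,\cdot)$ of $S$, uniformly in $x$. In the limit, $B$ is a product of boundedly many factors $B_z$ taken over zeros of $a_\pm$.

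\emph{Step 1: continuation to the lower half-plane.}
Almost everywhere on $\R$ we have $|a|=1$ and
\[
1=\frac{a_-}a\,a_+-\frac{b_-}a\,b_+,\qquad1=\frac a{a_-}\,\frac1{a_+}+\frac{b_-}{a_-}\,\frac{b_+}{a_+}.
\]
By \eqref{quad1} the first identity pairs two vectors of norm at most one when $s>0$. By \eqref{quad2} the second does so when $s<0$. In both cases, equality in the Cauchy--Schwarz inequality gives
\begin{equation}\label{refl}
a_-=a\,\overline{a_+},\qquad\beta_-=-a\,\overline{\beta_+},\qquad|a_+|^2+s|\beta_+|^2=1 .
\end{equation}
In the lower half-plane, define $a_+=(a_-/a)^*$ and $\beta_+=-(\beta_-/a)^*$. Bounded analytic functions with matching boundary values continue each other. So $a_+$ and $\beta_+$ are analytic across the positive axis, except at $\xi$ when $N=\infty$. Likewise $1/a_+$ and $\beta_+/a_+$ are analytic across the negative axis.

Near $0$ and $\infty$, the functions $a_+$ and $\lam\beta_+^2$ are bounded on $\Re\lam\ge0$, while $1/a_+$ and $\lam\beta_+^2/a_+^2$ are bounded on $\Re\lam\le0$. By Lemma~\ref{lem:jost}(iv) they have limits along both imaginary half-axes. By Lindel\"of's theorem these limits agree and are attained uniformly in each half-plane. Hence $a_+$ and $\beta_+$ are regular at $0$ and $\infty$, with $a_+(0)=1$, $|a_+(\infty)|=1$ and $\beta_+(\infty)=0$. The transfer matrix of \eqref{ode} is entire in $\lam$, so the continued functions still solve \eqref{ode}. The constant term at $\infty$ of the first equation gives
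\begin{equation}\label{recon}
S(x)=\lim_{\lam\to\infty}2i\lam\beta_+/a_+\quad\text{for almost every }x.
\end{equation}

\emph{Step 2: poles on the negative axis.}
Suppose that $(\beta_+,a_+)$ has a pole of order $k$ at $z<0$. By \eqref{ode} the order does not depend on $x$, and by Step 1 it is the order of the zero of $1/a_+$. We claim that $k\le Z[S](\{z\})$.

Let $x\to+\infty$, so that $S\one_{(-\infty,x)}\to S$. By Theorem~\ref{thm:data}, $a_-(x,\cdot)$ eventually has at most $Z[S](\{z\})$ zeros in the upper half of a small fixed disk about $z$, and they tend to $z$. Let $\pi_x$ be the monic polynomial whose roots are their conjugates. For large $x$, $a_+$ has small mass, so \eqref{quad2} holds for it with $B=1$. Together with \eqref{quad2} for $a_-$, this shows that $\pi_x/a_+$ is analytic and uniformly bounded on a smaller disk about $z$. Since $a_+\to1$ in $\C^+$, a subsequence converges to $(\lam-z)^l$ with $l\le Z[S](\{z\})$. Each term vanishes to order $k$ at $z$, so $k\le l$.

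\emph{Step 3: proof of (i) and (ii).}
Let $N<\infty$ and $d=\prod_j(1-\lam/\bar\lam_j)$. By Steps 1 and 2, $q=da_+$ is a polynomial of degree $N$ with $q(0)=1$, and $p=d\beta_+$ is a polynomial of degree less than $N$. Equations \eqref{ode}--\eqref{recon} become
\[
p_x=-2i\lam p+Sq,\quad q_x=-\lam\bar Sp,\quad qq^*+\lam pp^*=dd^*,\quad S=2ip_{N-1}/q_N .
\]
This proves (ii). For $N=1$ write $\lam_1=\rho e^{i\phi}$. The third relation gives $q=1-\lam e^{i\omega(x)}/\rho$ with $\omega$ real, and then the four relations give
\[
|S|^2=8\rho(\cos\omega-\cos\phi),\qquad\omega_x=\tfrac12|S|^2,\qquad S_x=-i\bigl(2\rho e^{-i\omega}+\tfrac12|S|^2\bigr)S .
\]
Up to translation, the nonconstant increasing solution is
\[
\tan\frac\omega2=\tan\frac\phi2\,\tanh(2\rho x\sin\phi)\quad(\phi<\pi),\qquad\tan\frac\omega2=4\rho x\quad(\phi=\pi).
\]
The phase of $S$ has derivative $-2\Re\lam_1-\frac34|S|^2$. This is \eqref{Q}, which proves (i).

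\emph{Step 4: proof of (iii).}
If no eigenvalue is embedded, $M$ is bounded in $\C^+$ by Steps 1 and 2. Let $\tilde S$ be the classical soliton built on the first $n$ eigenvalues and norming constants, with $n=N$ when $N$ is finite. It is a breather, so the preceding steps apply to its Jost matrix $\tilde M$. Fix $x$ and put $E=M\tilde M^{-1}$.

At each of the $n$ simple zeros of $\det\tilde M$, the matrices $M$ and $\tilde M$ have the same kernel. So $E$ is analytic and bounded in $\C^+$, with $\det E=\prod_{j>n}B_{\lam_j}$. By \eqref{refl}, $M$, $\tilde M$ and $E$ lie in $U(2)$ for $s>0$ and in $U(1,1)$ for $s<0$. Thus $E_{11}=\overline{E_{22}}\det E$ on $\R$, and the pairs $(E_{11},E_{21})$ and $(E_{22},E_{12})$ satisfy the hypotheses of Lemma~\ref{lem:trace}. The masses of $E_{11}$ and $E_{22}$ are nonnegative and add up to $4\sum_{j>n}\arg\lam_j$. Writing $E_{12}=\zeta e$, we deduce from $M=E\tilde M$ and \eqref{recon} that
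\begin{equation}\label{compare}
E_{22}(\infty)S(x)=E_{11}(\infty)\tilde S(x)+2i\lim_{\lam\to\infty}\lam e(\lam).
\end{equation}
If $n=N$, both masses vanish. Then $E=I$ and $S=\tilde S$.

If $N=\infty$, let $n\to\infty$. The masses tend to zero, so $E_{11}$ and $E_{22}$ tend to $1$ in $\C^+$ and at $\infty$, and \eqref{quad2} eventually holds with $B=1$. By Steps 1 and 2, $E_{22}$ and $e$ continue analytically to $|\lam|>2\sup|\lam_j|$. In the lower half-plane they equal $(E_{11}/\det E)^*$ and $-(\zeta^{-1}E_{21}/\det E)^*$. In this exterior region, \eqref{quad1} bounds $E_{22}$ on $\Re\lam\ge0$, \eqref{quad2} bounds $1/E_{22}$ on $\Re\lam\le0$, and $|\lam|^{1/2}|e|\le C\max(1,|E_{22}|)$, all uniformly in $n$. Vitali's theorem gives $E_{22}\to1$ locally uniformly there. On the real axis $s|e|^2=1-|E_{22}|^2\to0$, so Vitali's theorem also gives $e\to0$. By Cauchy's formula, the last term of \eqref{compare} tends to zero. Hence $\tilde S\to S$ almost everywhere. The $L^2$ norms converge by \eqref{trace}, so $\tilde S\to S$ in $L^2$.
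\end{proof}

\begin{thebibliography}{99}

\bibitem{BKV26} R. Badreddine, R. Killip, M. Vi\c{s}an, \emph{Asymptotic stability of Benjamin--Ono multisolitons in $L^2(\R)$}, arXiv:2606.12951.

\bibitem{BP22} H. Bahouri, G. Perelman, \emph{Global well-posedness for the derivative nonlinear Schr\"odinger equation}, Invent. Math. \textbf{229} (2022), 639--688.

\bibitem{BLM20} D. Bilman, L. Ling, P. D. Miller, \emph{Extreme superposition: rogue waves of infinite order and the Painlev\'e-III hierarchy}, Duke Math. J. \textbf{169} (2020), 671--760.

\bibitem{BJM18} M. Borghese, R. Jenkins, K. D. T.-R. McLaughlin, \emph{Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 887--920.

\bibitem{dB68} L. de Branges, \emph{Hilbert Spaces of Entire Functions}, Prentice-Hall, 1968.

\bibitem{By25} A. Byars, \emph{Modified scattering and asymptotic completeness for the derivative nonlinear Schr\"odinger equation}, arXiv:2508.16794.

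\bibitem{Ch26} X. Chen, \emph{Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS}, arXiv:2608.02534.

\bibitem{GG26} L. Gassot, P. G\'erard, \emph{Infinite-order multisoliton solutions to the Benjamin--Ono equation and soliton resolution}, arXiv:2603.15419.

\bibitem{GGM26} L. Gassot, P. G\'erard, P. D. Miller, \emph{A proof of the soliton resolution conjecture for the Benjamin--Ono equation}, arXiv:2601.10488.

\bibitem{Ge98} P. G\'erard, \emph{Description du d\'efaut de compacit\'e de l'injection de Sobolev}, ESAIM Control Optim. Calc. Var. \textbf{3} (1998), 213--233.

\bibitem{HKNV} B. Harrop-Griffiths, R. Killip, M. Ntekoume, M. Vi\c{s}an, \emph{Global well-posedness for the derivative nonlinear Schr\"odinger equation in $L^2(\R)$}, J. Eur. Math. Soc. (2026), arXiv:2204.12548.

\bibitem{HKV23} B. Harrop-Griffiths, R. Killip, M. Vi\c{s}an, \emph{Large-data equicontinuity for the derivative NLS}, Int. Math. Res. Not. (2023), arXiv:2106.13333.

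\bibitem{JLPS18} R. Jenkins, J. Liu, P. Perry, C. Sulem, \emph{Soliton resolution for the derivative nonlinear Schr\"odinger equation}, Comm. Math. Phys. \textbf{363} (2018), 1003--1049, arXiv:1710.03819.

\bibitem{JLPS20} R. Jenkins, J. Liu, P. Perry, C. Sulem, \emph{Global existence for the derivative nonlinear Schr\"odinger equation with arbitrary spectral singularities}, Anal. PDE \textbf{13} (2020), 1539--1578.

\bibitem{Ka96} S. Kamvissis, \emph{Long time behavior for the focusing nonlinear Schroedinger equation with real spectral singularities}, Comm. Math. Phys. \textbf{180} (1996), 325--341.

\bibitem{KN78} D. J. Kaup, A. C. Newell, \emph{An exact solution for a derivative nonlinear Schr\"odinger equation}, J. Math. Phys. \textbf{19} (1978), 798--801.

\bibitem{KV22} R. Killip, M. Vi\c{s}an, \emph{Orbital stability of KdV multisolitons in $H^{-1}$}, Comm. Math. Phys. \textbf{389} (2022), 1445--1473.

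\bibitem{KK24} T. Kim, S. Kwon, \emph{Soliton resolution for Calogero--Moser derivative nonlinear Schr\"odinger equation}, arXiv:2408.12843.

\bibitem{KV99} A. V. Kitaev, A. H. Vartanian, \emph{Asymptotics of solutions to the modified nonlinear Schr\"odinger equation: solitons on a nonvanishing continuous background}, SIAM J. Math. Anal. \textbf{30} (1999), 787--832.

\bibitem{KPR06} M. Klaus, D. E. Pelinovsky, V. M. Rothos, \emph{Evans function for Lax operators with algebraically decaying potentials}, J. Nonlinear Sci. \textbf{16} (2006), 1--44.

\bibitem{LPS18} J. Liu, P. Perry, C. Sulem, \emph{Long-time behavior of solutions to the derivative nonlinear Schr\"odinger equation for soliton-free initial data}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 217--265.

\bibitem{PT26} H.-Y. Pan, S.-F. Tian, \emph{Soliton resolution conjecture for the Benjamin--Ono equation in the sharp well-posedness space}, arXiv:2605.25327.

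\bibitem{Re11} C. Remling, \emph{The absolutely continuous spectrum of Jacobi matrices}, Ann. of Math. \textbf{174} (2011), 125--171.

\bibitem{SWY26} J. Shen, Y. Wu, C. Yang, \emph{Orbital stability of solitary wave solutions of the derivative nonlinear Schr\"odinger equation in the endpoint case}, arXiv:2610.15507.

\bibitem{TT12} T. Tao, C. Thiele, \emph{Nonlinear Fourier analysis}, arXiv:1201.5129.

\bibitem{TZ26} S.-F. Tian, T. Zhang, \emph{Soliton resolution conjecture for the Calogero--Moser derivative nonlinear Schr\"odinger equation in the scaling-critical space}, arXiv:2609.39471.

\bibitem{WCF21} Z. Wang, M. Chen, E. Fan, \emph{Long time asymptotics for the focusing nonlinear Schr\"odinger equation in the solitonic region with the presence of high-order discrete spectrum}, arXiv:2104.07301.

\end{thebibliography}

\end{document}
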